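# Deviation inequalities from pairwise correlations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Talagrand's convex distance inequality for dependent random variables under a hypothesis on pairs of variables only: the matrix of their largest conditional maximal correlations has bounded operator norm. This norm need not be small. The constant depends neither on the number of variables, nor on the number of their values, nor on the probabilities of these values. As consequences, we obtain Gaussian concentration under the spectral form of Dobrushin's condition, on the partite Ramanujan complexes with an absolute constant, and for ferromagnetic Ising models with bounded zero-field covariance.

**Introduction.** Let $\mu$ be a probability measure on a product of $n$ finite sets. The convex distance from a point $x$ to a set $A$ is
$$d_A(x)=\max_{\alpha\ge0,\ |\alpha|=1}\ \min_{y\in A}\sum_{i:\,x_i\ne y_i}\alpha_i ,$$
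where $|\cdot|$ is the Euclidean norm. Talagrand [16] proved that a product measure satisfies
$$\int e^{d_A^2/4K}\,d\mu\le \frac1{\mu(A)}\tag{1}$$
with $K=1$. For dependent coordinates, inequalities of this type were obtained by Samson [15], Marton [11] and Paulin [13]. Their hypotheses are mixing or Dobrushin conditions, expressed by total variation distances between conditional laws.

We are concerned with the question whether control of the dependence in $L^2$ is enough. Peyre [14] derived central limit theorems and spectral gaps from conditional maximal correlations. Leake and Oveis Gharan [9] showed that Dobrushin's condition, rewritten with these correlations, still gives polynomial mixing. Chen, Liu and Vigoda [4] reached entropy inequalities from spectral hypotheses, but they need a graph of bounded degree and a lower bound on the conditional probabilities.

High-dimensional expanders show the difficulty. Their coordinates are weakly correlated in $L^2$, while the conditional laws given two different vertices are usually mutually singular. For complexes whose links of codimension two have second eigenvalue at most $\lambda/(n-1)$, with $\lambda<1$, Dikstein and Hopkins [5] proved exponential, rather than Gaussian, tails for Lipschitz functions (see [17], [18] for subsequent work on concentration in these complexes).

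We show that (1) holds with $K=\exp(CL^5)$ whenever the matrix of conditional maximal correlations has norm at most $L$, where $L\ge1$ is arbitrary and $C$ is absolute. This gives the Gaussian tails on all partite complexes in the range of [5]. It also applies to complexes far outside that range, whose link eigenvalues do not tend to $0$ with $n$.

Section I contains the definitions and three lemmas. In section II we state a Proposition and deduce from it our Theorem, which bounds a product of two exponential integrals, in the manner of Maurey's property $(\tau)$ [12]. We condition both integrals on the same values of the coordinates, much as Dikstein and Hopkins follow two sets through successive links. At the same time we raise the exponent, as in hypercontractivity arguments (see [2]). The Proposition is proved in section III, and the applications are in section IV.

## I. Conditional correlations

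The maximal correlation $\operatorname{cor}(Y,Z)$ is the least $r\ge0$ such that $\operatorname{Var}\mathbb E[f(Y)\mid Z]\le r^2\operatorname{Var}f(Y)$ for all $f$. Equivalently, $\operatorname{Cov}(f(Y),g(Z))^2\le r^2\operatorname{Var}f(Y)\operatorname{Var}g(Z)$ for all $f,g$.

Let $X=(X_1,\dots,X_n)$ have law $\mu$, with finite support $\Omega$. A *pinning* consists of a set $S\subset\{1,\dots,n\}$ of *free* coordinates and an event $\{X_i=x_i \text{ for all } i\notin S\}$ of positive probability. For $j\ne k$, let $R_{jk}$ be the largest value of $\operatorname{cor}(X_j,X_k)$ conditionally on a pinning that leaves $j$ and $k$ free, and let $R_{jj}=0$. We call $R$ the *conditional correlation matrix* of $X$. We set
$$L=\max(1,\|R\|),$$
where $\|\cdot\|$ is the operator norm on $\ell_2^n$.

The first lemma is a simple case of the tensorization results of [14].

**Lemma 1.** *Let $G,G'$ be disjoint. Under any pinning that leaves them free,*
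$$\operatorname{cor}(X_G,X_{G'})^2\le\sum_{j\in G,\,k\in G'}R_{jk}^2 .$$

Proof: Reveal the coordinates of $G$ one after the other. For a function $g$ of $X_k$, the martingale increment produced by $X_j$ has variance at most $R_{jk}^2\operatorname{Var}g$. Hence $\operatorname{cor}(X_G,X_k)^2\le\sum_{j\in G}R_{jk}^2$ under every pinning. Now repeat the argument for a function of $X_G$, revealing the coordinates of $G'$.

**Lemma 2.** *There is an absolute constant $C_1\ge1$ with the following property. Let $\rho$ be a symmetric matrix with zero diagonal that dominates entrywise the conditional correlation matrix of $(Y_1,\dots,Y_N)$. Assume that*
$$\sum_{i,j}\rho_{ij}t_it_j\le\sum_i\eta_it_i^2\qquad\text{for all }t\ge0 .$$
*If $\theta_i$ is a function of $Y_i$ with $|\theta_i|\le\tau_i\le2$ and $C_1\eta_i\tau_i\le1$, then*
$$\log\mathbb E\,e^{\sum_i\theta_i}\le\sum_i\mathbb E(e^{\theta_i}-1)+C_1\sum_i\eta_i\,\mathbb E\theta_i^2 .$$

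Proof: We take $C_1=24e^6$. By a limiting argument we may assume that all $\eta_i>0$. Let $b_i=e^{2\tau_i}-1\le27\tau_i$, and view $b$ and $\eta$ as diagonal matrices. The matrix $\eta^{-1/2}\rho\,\eta^{-1/2}$ has nonnegative entries, so its norm is at most $1$. Since $\eta_ib_i\le\frac12$, the matrix
$$\tilde\rho=\sum_{r\ge0}\rho(b\rho)^r\quad\text{satisfies}\quad\|\eta^{-1/2}\tilde\rho\,\eta^{-1/2}\|\le2 .$$
For $s\in[0,1]^N$, let $\mathbb P_s$ have density proportional to $\exp\sum_i s_i\theta_i$. We claim that under $\mathbb P_s$
$$\operatorname{cor}(Y_i,Y_j)\le e^4\tilde\rho_{ij}\qquad(i\ne j).$$

Let $\pi_i^s$ be the law of $Y_i$ under $\mathbb P_s$, seen as a vector, and put
$$d_i=\max_{s:\,s_i=0}\Big|\sqrt{\pi_i^s}-\sqrt{\pi_i^0}\Big|,\qquad\sigma_i^2=\max_s\mathbb E_s\theta_i^2,\qquad\alpha_i^2=\mathbb E\theta_i^2 .$$
Replacing $s_i$ by $0$ changes the density by a factor at most $e^4$, so $\sigma_i\le e^2(\alpha_i+\tau_id_i)$. When $s_i=0$, the derivative of $\sqrt{\pi_i^{us}}$ with respect to $u\in[0,1]$ has norm
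$$\tfrac12\Big(\operatorname{Var}_{us}\mathbb E_{us}\Big[\sum_js_j\theta_j\,\Big|\,Y_i\Big]\Big)^{1/2}\le\tfrac12e^4\sum_j\tilde\rho_{ij}\sigma_j$$
by the claim. Thus $d\le\frac12e^4\tilde\rho\sigma$, and
$$|\eta^{-1/2}d|\le e^4|\eta^{1/2}\sigma|\le e^6|\eta^{1/2}\alpha|+e^6C_1^{-1}|\eta^{-1/2}d| .$$
It follows that $|\eta^{-1/2}d|\le2e^6|\eta^{1/2}\alpha|$.

Let $s(i)$ be the indicator of $\{1,\dots,i-1\}$. Since $|e^{\theta_i}-1|\le4|\theta_i|$, we get
$$\log\mathbb E\,e^{\sum\theta_i}=\sum_i\log\mathbb E_{s(i)}e^{\theta_i}\le\sum_i\mathbb E_{s(i)}(e^{\theta_i}-1)\le\sum_i\Big(\mathbb E(e^{\theta_i}-1)+8\alpha_id_i+4\tau_id_i^2\Big).$$
The last two terms contribute at most $(16e^6+16e^{12}/C_1)\,|\eta^{1/2}\alpha|^2\le C_1|\eta^{1/2}\alpha|^2$, as required.

Proof of the claim: Each factor $e^{s_l\theta_l}$ is proportional to some $1+u(Y_l)$ with $0\le u\le b_l$. We introduce these factors one at a time. Let $\nu'=(1+u(Y_l))\nu/Z$, and let $r,r'$ be the conditional correlation matrices for $\nu,\nu'$. We show that, for distinct $i,j,l$,
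$$r'_{il}\le\sqrt{1+b_l}\;r_{il},\qquad r'_{ij}\le r_{ij}+b_l\,r_{il}r_{lj}.\tag{2}$$

Multiplying by the factor commutes with pinning, and has no effect when $l$ is pinned. It is therefore enough to bound the correlations under $\nu'$ itself. Let $f,g$ be functions of $Y_i,Y_j$, and note that $\operatorname{Var}_{\nu'}f\ge Z^{-1}\operatorname{Var}_\nu f$. The function $\mathbb E[f\mid Y_l]$ is the same for both measures, and its $\nu'$-variance is at most $(1+b_l)Z^{-1}r_{il}^2\operatorname{Var}_\nu f$. This gives the first inequality.

For the second, we write $\nu'$ as a mixture of pinnings (compare [3]): the measure $\nu$ has weight $1/Z$, and $\nu(\,\cdot\mid Y_l=y)$ has weight $\nu(Y_l=y)u(y)/Z$. The average covariance of $f,g$ inside the components is at most $r_{ij}(\operatorname{Var}_{\nu'}f\operatorname{Var}_{\nu'}g)^{1/2}$ in absolute value. The means of $f$ in the components have variance at most
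$$b_lZ^{-1}\operatorname{Var}_\nu\mathbb E[f\mid Y_l]\le b_l\,r_{il}^2\operatorname{Var}_{\nu'}f,$$
and similarly for $g$. This proves (2).

Give a walk the weight equal to the product of the $\rho$'s along its edges and of the $b$'s at its interior vertices. Suppose the factors indexed by a set $V$ have been introduced. By induction from (2), the $(i,j)$ entry is at most $\prod_{l\in V\cap\{i,j\}}\sqrt{1+b_l}$ times the total weight of the walks from $i$ to $j$ with interior vertices in $V$. This is at most $e^4\tilde\rho_{ij}$.

We also need an inequality between real numbers. For $d\in\mathbb R$, let
$$J(d)=\max_{|\theta|\le2}\big(d\theta-2(\cosh\theta-1)\big),$$
and let $\theta(d)$ be the point where the maximum is attained.

**Lemma 3.** *We have $\theta(d)^2\le J(d)$. Moreover, there is an absolute constant $C_2\ge1$ such that the concave function $h(\gamma)=\gamma-C_2\gamma^{4/3}$ satisfies*
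$$J(p-q)\ge p+q-2+q\,h(\gamma)$$
*whenever $p,q,\gamma\ge0$ and $pq\le e^{-\gamma}$.*

Proof: The function $J$ is even. For $d\ge0$, put $t=\operatorname{arsinh}(d/2)$, so that $\theta(d)=\min(t,2)$. Since $d\ge2\sinh\theta(d)$, we have $J(d)\ge\int_0^{\theta(d)}2s\cosh s\,ds\ge\theta(d)^2$.

Let $r=\sqrt{d^2+4}$. The derivative of $J-r$ with respect to $d$ is $\min(t,2)-\tanh t$. It is positive for $d>0$, is equivalent to $d^3/24$ at $0$, and tends to $1$ at infinity. Hence, for an absolute $c>0$ and all real $d$,
$$J(d)\ge r-2+c\min(d^4,|d|).$$
Now take $d=p-q$. Then $r^2-(p+q)^2=4(1-pq)\ge0$, and so
$$r-(p+q)\ge\frac2r(1-e^{-\gamma})\ge0 .$$
This settles the case $h(\gamma)\le0$.

Otherwise $\gamma<C_2^{-3}$. Since $r\le2+|d|$, we have
$$r-(p+q)\ge\gamma-\tfrac12\gamma^2-\tfrac12|d|\gamma .$$
Also $q\le1+|d|$, so that $q\,h(\gamma)\le h(\gamma)+|d|\gamma$. It remains to check that
$$c\min(d^4,|d|)+C_2\gamma^{4/3}\ge\tfrac12\gamma^2+\tfrac32|d|\gamma .$$
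For $C_2$ large, this follows from Young's inequality when $|d|\le1$, and from $\gamma<C_2^{-3}$ when $|d|\ge1$.

## II. The deviation inequality

We shall attach to each free coordinate a weight, which decreases when coordinates correlated with it are pinned. The next statement collects the properties of these weights. We write $H$ for relative entropy, and $C$ for absolute constants.

**Proposition.** *There are a number $1\le M\le\exp(CL^5)$ and weights $W_j(S)$, equal to $0$ for $j\notin S$ and lying in $[1,M]$ for $j\in S$, with the following property. Every set $S$ has a partition into cells $G$, with numbers $r_G\ge0$ and $g_{jG}\ge0$ $(j\in S)$, such that:*

(a) *$W_j(S\setminus G)\le(1-g_{jG})\,W_j(S)$.*

(b) *$\sum_Gr_Gg_{jG}\ge1$ for every $j\in S$, and $\sum_{j\in S}g_{jG}\le M$ for every cell $G$.*

(c) *Let $\nu$ be $\mu$ conditioned on a pinning with free set $S$. Let $\nu_1,\nu_2\ll\nu$ be probability measures, and let $p_G,q_G$ be the conditional expectations under $\nu$ of their densities, given $X_G$. Then*
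$$H(\nu_1|\nu)+H(\nu_2|\nu)\ge\sum_Gr_G\int J(p_G-q_G)\,d\nu .$$

We admit this until section III.

**Theorem.** *There is a number $K\le\exp(CL^5)$ with the following property. If $\varphi,\psi:\Omega\to\mathbb R$ and $a:\Omega\to[0,\infty)^n$ satisfy*
$$\psi(x)\le\varphi(y)+\sum_{i:\,x_i\ne y_i}a_i(x)\qquad\text{for all }x,y\in\Omega,$$
*then*
$$\Big(\int e^{\psi-K|a|^2}d\mu\Big)\Big(\int e^{-\varphi}d\mu\Big)\le1 .$$

Proof: Let $\kappa=((16C_2)^3M)^{-1}$. Define $f$ on $[0,\infty)$ by
$$f(z^2)=\kappa zI(z),\qquad I(z)=\int_0^z(1+t^{2/3})^{-3}dt\qquad(z\ge0).$$
Since $f'(z^2)=\frac\kappa2\big(I(z)/z+I'(z)\big)$ is positive and decreasing, $f$ is increasing and concave, and $f(u)\le\kappa u$. Also $I(\infty)=3\pi/16>\frac12$.

Write $u=z^2$ and $s=z^{2/3}/(1+z^{2/3})$. Then
$$\Delta(u):=2uf'(u)-f(u)=\kappa s^3 ,$$
and the mean value theorem, applied to $r\mapsto(1+r)^{-3}$ between $z^{2/3}/4$ and $z^{2/3}$, gives
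$$uf'(u)-\Delta(u)=\frac{\kappa z}2\int_0^z\big(I'(t)-I'(z)\big)dt\ge\frac{\kappa z^2}{16}\big(I'(z/8)-I'(z)\big)\ge\frac{\kappa s^4}8 .$$
The function $\beta(u)=\kappa(s^3+s^4/8)$ satisfies $\beta^{4/3}\le2\kappa^{4/3}s^4$. By the choice of $\kappa$, we obtain
$$\beta(u)\le uf'(u),\qquad\beta(u)-C_2M^{1/3}\beta(u)^{4/3}\ge\Delta(u)\ge0 .\tag{3}$$

Consider $\lambda\ge1$ and a pinning $\sigma$, with free set $S$ and conditional measure $\nu$. Set $u_j=\lambda^2W_j(S)(2a_j/\kappa)^2$, which is a function on $\Omega$, and
$$Z_1=\int e^{-\lambda\varphi}d\nu,\qquad Z_2=\int e^{\lambda\psi-\sum_jf(u_j)}d\nu,\qquad\Theta_\sigma(\lambda)=\frac1\lambda\log(Z_1Z_2).$$
We claim that $\Theta_\sigma'(\lambda)\ge0$ whenever $\sigma$ maximizes $\Theta_\sigma(\lambda)$ among all pinnings.

There are finitely many pinnings, so the claim implies that $\max_\sigma\Theta_\sigma$ is nondecreasing. For $j\in S$, the limit of $f(u_j)/\lambda$ as $\lambda\to\infty$ is at least $a_j$. Two points of the support of $\nu$ differ only inside $S$, so
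$$\limsup_{\lambda\to\infty}\Theta_\sigma(\lambda)\le\max_{x,y\in\operatorname{supp}\nu}\Big(\psi(x)-\varphi(y)-\sum_{j\in S}a_j(x)\Big)\le0 .$$
Hence $\Theta_\sigma(1)\le0$ for every $\sigma$. When all coordinates are free, this gives the Theorem with $K=4M/\kappa$, because $f(u)\le\kappa u$.

Proof of the claim: Let $\nu_1,\nu_2$ be the probability measures obtained by normalizing the integrands of $Z_1,Z_2$. Differentiation gives
$$\lambda^2\Theta_\sigma'(\lambda)=H(\nu_1|\nu)+H(\nu_2|\nu)-\int\sum_{j\in S}\Delta(u_j)\,d\nu_2 .\tag{4}$$

Let $G$ be a cell of $S$, and extend $\sigma$ by pinning $X_G$ to a value $y$ of positive $\nu$-probability. This multiplies $Z_1$ by $p_G(y)$. By (a), (3) and the concavity of $f$, it lowers $\sum_jf(u_j)$ by at least
$$\Gamma_G=\sum_{j\in S}g_{jG}\,\beta(u_j).$$
By Jensen's inequality, $Z_2$ is then multiplied by at least $q_G(y)e^{\gamma_G(y)}$, where $\gamma_G=\mathbb E_{\nu_2}[\Gamma_G\mid X_G]$. Since $\sigma$ is a maximizer, we must have $p_Gq_G\le e^{-\gamma_G}$ on the support of $\nu$.

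Lemma 3 and the concavity of $h$ now give
$$\int J(p_G-q_G)\,d\nu\ge\int h(\gamma_G)\,d\nu_2\ge\int h(\Gamma_G)\,d\nu_2 .$$
By Hölder's inequality and (b), $\Gamma_G^{4/3}\le M^{1/3}\sum_jg_{jG}\beta(u_j)^{4/3}$. Thus $h(\Gamma_G)\ge\sum_jg_{jG}\Delta(u_j)$ by (3). Multiply by $r_G$ and sum over the cells. By (c) and (b), the right side of (4) is nonnegative.

**Corollary 1.** *With the same constant $K$:*

(i) *Inequality (1) holds for every nonempty $A\subset\Omega$.*

(ii) *If $a\in[0,\infty)^n$ and $|F(x)-F(y)|\le\sum_{i:\,x_i\ne y_i}a_i$ on $\Omega$, then $\mathbb E\,e^{t(F-\mathbb EF)}\le e^{Kt^2|a|^2}$ for all real $t$.*

(iii) *If $\Omega\subset[0,1]^n$, then $\mu$ has the convex property $(\tau)$ of [12] with cost $|x|^2/4K$. That is, for every convex $\varphi:\mathbb R^n\to\mathbb R$,*
$$\Big(\int\exp\inf_z\Big\{\varphi(z)+\frac{|x-z|^2}{4K}\Big\}\,d\mu(x)\Big)\Big(\int e^{-\varphi}d\mu\Big)\le1 .$$

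Proof: For (i), let $\alpha(x)$ attain the maximum defining $d_A(x)$. Take $\psi=d_A^2/2K$ and $a=d_A\alpha/2K$, and let $\varphi$ be $0$ on $A$ and $\max\psi$ elsewhere.

For (ii), take $\varphi=\psi=tF$ with the weights $|t|a$, and use Jensen's inequality.

For (iii), let $z$ attain the infimum. Then $\xi=(x-z)/2K$ is a subgradient of $\varphi$ at $z$. Take $\psi(x)=\varphi(z)+\langle\xi,x-z\rangle$ and $a_i(x)=|\xi_i|$. The infimum is equal to $\psi(x)-K|a(x)|^2$.

**Remark 1.** If the $X_i$ are $n\ge2$ copies of one random sign, then $L=n-1$, and (ii) forces $K\ge n/8$. So $K$ must grow at least linearly with $L$. We do not know the true order of growth.

## III. Construction of the weights

We treat the small and the large entries of $R$ separately. Fix $0<\delta\le1$, and let $R'$ be obtained from $R$ by replacing the entries larger than $\delta$ by $0$. For a matrix $\chi$ and sets $T,G$, we write $\chi(T,G)=\sum_{j\in T,\,i\in G}\chi_{ji}$.

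**Lemma 4.** *There are numbers $w_j(S)\in[0,4]$, and for every $S$ a nonnegative matrix $\chi=(\chi_{ji})_{j,i\in S}$, such that:*

(i) *$w_j(S)-w_j(S\setminus G)\ge\chi(\{j\},G)$ for all $j\in S$ and $G\subset S$.*

(ii) *The entries of $\chi$ are at most $3\sqrt\delta$, and its row and column sums are at most $4$.*

(iii) *For every partition of $S$ into cells $G$, and all $t_G\ge0$,*
$$\sum_{G\ne G'}R'(G,G')\,t_Gt_{G'}\le128L\sum_G|G|^2\chi(G,S\setminus G)\,t_G^2 .$$

Proof: Round each coordinate of $\sum_{r\ge0}(R'/2L)^r\mathbf 1$ down to a power of $2$. This gives a vector $v_j=2^{\ell(j)}$ with $R'v\le4Lv$. The matrix $P_{jk}=R'_{jk}v_k/(4Lv_j)$ has row sums at most $1$.

For an integer $D\ge0$, let $I(k,D)=\{j:\ell(j)=\ell(k)-D\}$. For $j\in I(k,D)$ we have
$$2^DP_{kj}=2^{-D}P_{jk}=R'_{jk}/4L\le\delta,\qquad P_{kj}\le4^{-D}.\tag{5}$$
Define
$$s(k,D)=4^{-D}+\sum_{i\in S\cap I(k,D)}P_{ki},\qquad N(k,D)=2^{-D}+\sum_{i\in I(k,D)}P_{ki},\qquad\omega=\sqrt{s/N}.$$
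Only $s$ and $\omega$ depend on $S$. We have $\sum_DN(k,D)\le3$ and $2^{-D}/\sqrt2\le\omega(k,D)\le1$.

Write $j\preceq k$ when $\ell(j)\le\ell(k)$. In this case, let $s_{kj}$, $\omega_{kj}$ and $x_{kj}$ denote the values of $s$, $\omega$ and $4^{-D}/s$ at $(k,D)$, with $D=\ell(k)-\ell(j)$. Put
$$w_j(S)=\sum_{D\ge0}N(j,D)\,\omega(j,D)+\sum_{k\in S,\,k\succeq j}P_{jk}\,\omega_{kj}\le4,$$
and $\chi=\chi^1+\chi^2+\chi^3$, where
$$\chi^1_{ji}=\mathbf 1_{i\preceq j}\frac{P_{ji}}{2\omega_{ji}},\qquad\chi^2_{ji}=\mathbf 1_{\ell(i)=\ell(j)}\sum_{k\in S,\,k\succeq j}P_{jk}\,\omega_{kj}\frac{P_{ki}}{2s_{kj}},\qquad\chi^3_{jk}=\mathbf 1_{k\succeq j}\,\tfrac12P_{jk}\,\omega_{kj}\,x_{kj}^2 .$$

For (i), use the concavity of the square root. Removing $G$ lowers the first sum in $w_j$ by at least $\chi^1(\{j\},G)$. In the second sum, a term with $k\notin G$ decreases by at least its contribution to $\chi^2(\{j\},G)$. A term with $k\in G$ disappears, and its total contribution to row $j$ of $\chi^2+\chi^3$ is at most $P_{jk}\omega_{kj}/2$. This proves (i). Taking $G=S$ bounds the row sums.

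For the rest of (ii), we examine the three matrices in turn.

- By (5), $\chi^1_{ji}\le\min(\delta,P_{ij})$. So the column sums of $\chi^1$ are at most $1$.
- In $\chi^2$ we have $s\ge P_{ki}$ and $N\ge2^{-D}$, so $\omega P_{ki}/s=P_{ki}/\sqrt{sN}\le\sqrt\delta$. Hence $\chi^2_{ji}\le\sqrt\delta$. Also $P_{jk}P_{ki}=P_{ik}P_{kj}$ when $\ell(i)=\ell(j)$. Summing first over $j$ and then over $k$, we see that the column sums of $\chi^2$ are at most $\frac12$.
- We have $\omega x=4^{-D}/\sqrt{sN}\le2^{-D/2}$. Hence $\chi^3_{jk}\le2^{-D/2}P_{jk}\le\sqrt\delta$, and also $\chi^3_{jk}\le2^{-D/2}P_{kj}/(2s_{kj})$. The column sums of $\chi^3$ are at most $\frac12\sum_D2^{-D/2}<2$.

For (iii), let $j\preceq k$ lie in different cells $G\ni j$ and $G'\ni k$. Since $R'_{jk}=4L\sqrt{P_{jk}P_{kj}}$,
$$2R'_{jk}t_Gt_{G'}\le4L\big(P_{jk}\omega_{kj}\,t_G^2+2\chi^1_{kj}\,t_{G'}^2\big).\tag{6}$$
Let $y=s_{kj}^{-1}\sum P_{ki}$, the sum being over the $i\in S\setminus G$ with $\ell(i)=\ell(j)$. By (5), $1\le y+(|G|+1)x_{kj}$. Therefore $y+x_{kj}^2\ge1/(16|G|^2)$.

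The contribution of $k$ to $(\chi^2+\chi^3)(\{j\},S\setminus G)$ is $\frac12P_{jk}\omega_{kj}(y+x_{kj}^2)$, which is thus at least $P_{jk}\omega_{kj}/(32|G|^2)$. Summing (6) over all pairs $j\preceq k$ in different cells gives (iii).

We can now prove the Proposition. We choose, in this order,
$$\varepsilon=\frac1{4104\,C_1L},\qquad m=\lceil2/\varepsilon\rceil,\qquad\xi_0=\frac1{512\,C_1Lm^2},\qquad\Lambda=\frac4{\varepsilon\xi_0},\qquad\delta=\frac1{(3\Lambda m^2)^2},$$
and apply Lemma 4 with this $\delta$. Join $j$ and $k$ by an edge when $R_{jk}>\delta$. The degrees of this graph are at most $L^2/\delta^2$. As in [4], small connected components will be handled as single variables.

Given $S$, call a component $G$ of the graph induced on $S$ *quiet* if $|G|<m$ and $\chi(G,S)\le\xi_0$. The points of $S$ outside the quiet components are called *noisy*. The cells are the quiet components and the singletons of noisy points. For a quiet cell, put $\xi_G=\chi(G,S\setminus G)\le\xi_0$. We define
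$$r_G=1-\frac{\xi_G}{2\xi_0}\quad\text{for quiet cells},\qquad r_G=\varepsilon\quad\text{for noisy cells}.$$
In both cases $r_G\ge\varepsilon$.

We first check (c). By Lemma 1, the numbers $\rho_{GG'}=R(G,G')$, for $G\ne G'$, dominate the conditional correlations of the variables $X_G$ under $\nu$. An edge between different cells joins two noisy points, so these edges contribute at most $L\sum_{\text{noisy}}t_G^2$ to the quadratic form of $\rho$. By Lemma 4, the hypothesis of Lemma 2 holds with
$$\eta_G=128Lm^2\xi_G\quad\text{for quiet cells},\qquad\eta_G=513L\quad\text{for noisy cells}.$$

Let $\zeta_G=1$ for quiet cells and $\zeta_G=2\varepsilon$ for noisy cells, and let $\theta_G=\zeta_G\,\theta(p_G-q_G)$. Then $|\theta_G|\le2\zeta_G$, and our constants give
$$2C_1\zeta_G\eta_G\le\tfrac12,\qquad\zeta_G(1-2C_1\zeta_G\eta_G)=r_G .$$
Recall that $H(\nu'|\nu)\ge\int F\,d\nu'-\log\int e^Fd\nu$. We use this with $F=\sum\theta_G$ for $\nu_1$ and $F=-\sum\theta_G$ for $\nu_2$. Lemma 2 yields
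$$H(\nu_1|\nu)+H(\nu_2|\nu)\ge\sum_G\int\Big((p_G-q_G)\theta_G-2(\cosh\theta_G-1)-2C_1\eta_G\theta_G^2\Big)d\nu .$$
We have $\cosh(\zeta\theta)-1\le\zeta(\cosh\theta-1)$ for $0\le\zeta\le1$, and $\theta(d)^2\le J(d)$. So the integrand is at least $r_GJ(p_G-q_G)$, which is (c).

We turn to the weights. A *cluster* is a nonempty connected set of at most $m$ points. A cluster can be traversed by a walk of length at most $2m$, so each point lies in at most $Q=(1+L^2/\delta^2)^{2m}$ clusters. For a cluster $T$, put
$$V_T(S)=\mathbf 1_{T\subset S}\prod_{i\in T}\big(2m\,e^{\Lambda w_i(S)}\big),\qquad W_j(S)=\sum_{T\ni j}V_T(S).$$
Then $W_j(S)=0$ for $j\notin S$, and $1\le W_j(S)\le Q(2m)^me^{4\Lambda m}$ for $j\in S$.

For a cluster $T\subset S$ and a cell $G$, we have $\Lambda\chi(T,G)\le3\Lambda m^2\sqrt\delta=1$. Let $k_{TG}=1$ if $T$ meets $G$, and $k_{TG}=\frac12\Lambda\chi(T,G)$ otherwise. In both cases $k_{TG}\ge\frac12\Lambda\chi(T,G)$. Lemma 4 (i) gives $V_T(S\setminus G)\le(1-k_{TG})V_T(S)$. Hence (a) holds with
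$$g_{jG}=\frac1{W_j(S)}\sum_{T:\ j\in T\subset S}V_T(S)\,k_{TG}.$$
The bound on the column sums of $\chi$ gives
$$\sum_jg_{jG}\le m\sum_{T\subset S}k_{TG}\le m^2Q(1+2\Lambda).$$
Since $m\le CL$ and $\Lambda\le CL^4$, this bound and the bound on $W_j$ are both at most $\exp(CL^5)$. We let $M$ be the larger of the two.

It remains to show that $\sum_Gr_Gg_{jG}\ge1$. Consider the clusters with $j\in T\subset S$. Each is contained in a maximal one $T'$, and
$$\sum_{T\subset T'}V_T(S)\le\Big(1+\frac1{2m}\Big)^mV_{T'}(S)\le2V_{T'}(S).$$
So the maximal clusters carry at least half of $W_j(S)$. Let $U$ be the component of $j$ in $S$. There are three cases.

If $|U|\ge m$, every maximal cluster $T'$ consists of $m$ noisy points. Then $\sum_Gr_Gk_{T'G}\ge\varepsilon m\ge2$, which suffices.

If $|U|<m$ and $U$ is not quiet, the only maximal cluster is $U$. Again $\sum_Gr_Gk_{UG}\ge\frac12\varepsilon\Lambda\chi(U,S)\ge2$.

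If $U$ is quiet, then $g_{jU}=1$, and $g_{jG}\ge\frac14\Lambda\chi(U,G)$ for the other cells. Therefore
$$\sum_Gr_Gg_{jG}\ge1-\frac{\xi_U}{2\xi_0}+\frac{\varepsilon\Lambda}4\,\xi_U\ge1 .$$
This completes the proof of the Proposition.

## IV. Complexes and spin systems

For $j\ne k$, let $c_{jk}$ be the largest value of $\operatorname{cor}(X_j,X_k)$ given all the other coordinates, and let $c_{jj}=0$. This is the spectral influence matrix of [9], where it is shown that $\|c\|$ is at most the spectral radius of Dobrushin's matrix. We say that $\mu$ is *connected* if, under every pinning, any two points of the support can be joined within the support by changing one coordinate at a time.

**Corollary 2.** *If $\mu$ is connected and $\|c\|\le1-\varepsilon$ for some $\varepsilon>0$, then the Theorem and Corollary 1 hold with $K\le\exp(C\varepsilon^{-5})$.*

Proof: It suffices to show that $R\le(\mathrm{Id}-c)^{-1}$ entrywise. Related bounds appear in [8] and [9]; we give a proof by the method of Helffer and Sjöstrand [7]. We work in $L^2$ under a pinning with free set $S$. For $i\in S$, let $D_iu=u-\mathbb E[u\mid X_l,\ l\ne i]$. We first show that
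$$\langle D_iu,D_lu\rangle\ge-c_{il}\|D_iu\|_2\|D_lu\|_2\qquad(i\ne l).\tag{7}$$

Fix the coordinates other than $i$ and $l$. On centered functions, the product of the projections $\mathrm{Id}-D_i$ and $\mathrm{Id}-D_l$ has norm at most $c_{il}$. By Jordan's lemma, this space is an orthogonal sum of irreducible common invariant subspaces of dimension one or two. On a piece of dimension one, the left side of (7) is nonnegative. On a piece of dimension two, the ranges of $D_i$ and $D_l$ are lines whose acute angle has cosine at most $c_{il}$. Summing and averaging with the Cauchy–Schwarz inequality gives (7).

Let $f,g$ be centered functions of $X_j,X_k$. By connectedness we can solve $\sum_{i\in S}D_iu=g$. Put $\alpha_i=\|D_iu\|_2$. Taking the inner product with $D_iu$ and using (7), we get
$$\alpha_i-\sum_{l\in S}c_{il}\alpha_l\le\|g\|_2\,\mathbf 1_{i=k}.$$
Iteration gives $\alpha_j\le\big((\mathrm{Id}-c)^{-1}\big)_{jk}\|g\|_2$. Finally, $\langle f,g\rangle=\langle D_jf,D_ju\rangle\le\|f\|_2\,\alpha_j$.

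Let $X$ be a random maximal face of a connected $n$-partite complex. Then $c_{jk}$ is the worst nontrivial eigenvalue of the bipartite links of type $\{j,k\}$. In the range studied in [5] we have $\|c\|\le\lambda<1$, so Corollary 2 applies. The next example is outside that range when $q$ is fixed and $n$ is large.

**Corollary 3.** *Let $q$ be a prime power and $n\ge3$. Let $X$ be a uniform complete flag of $\mathbb F_q^{\,n+1}$, or a uniform chamber of a finite $n$-partite complex covered by a building of type $\tilde A_{n-1}$ with residue field $\mathbb F_q$, such as a partite Ramanujan complex of [10]. Then the Theorem and Corollary 1 hold with an absolute constant $K$.*

Proof: These complexes and their links are connected by galleries, so $\mu$ is connected. A link of codimension two is a complete bipartite graph unless its two types are adjacent. In that case it is the incidence graph of a projective plane of order $q$, whose maximal correlation is $\sqrt q/(q+1)$. Each type is adjacent to at most two others, so $\|c\|\le2\sqrt q/(q+1)\le2\sqrt2/3<1$.

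**Remark 2.** In these examples Dobrushin's coefficient between adjacent types is $q/(q+1)$. His condition therefore fails for every $q$.

Our last application makes no use of the matrix $c$. Let $\mu$ be the measure on $\{-1,1\}^n$ proportional to $\exp\big(\sum_{j<k}\beta_{jk}x_jx_k+\sum_jb_jx_j\big)$, where $\beta_{jk}\ge0$ and the field $b$ is arbitrary. Let $\Sigma$ be the covariance matrix of the same model with $b=0$.

**Corollary 4.** *The Theorem and Corollary 1 hold for $\mu$ with $K\le\exp(C\|\Sigma\|^5)$.*

Proof: The inequality of Ding, Song and Sun [6] implies that, for every field and every pinning that leaves $j,k$ free,
$$\mathbb E[X_j\mid X_k=1]-\mathbb E[X_j\mid X_k=-1]\le2\Sigma_{jk}.$$
The left side equals $2\operatorname{Cov}(X_j,X_k)/\operatorname{Var}X_k$, and it is nonnegative by the FKG inequality. Multiplying by the same bound with $j$ and $k$ exchanged gives $R_{jk}\le\Sigma_{jk}$. Hence $L\le\|\Sigma\|$.

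**Remark 3.** Applied to linear functions in zero field, Corollary 1 (ii) gives $\|\Sigma\|\le8K$. So a family of ferromagnets satisfies the Theorem with one constant, in all fields, if and only if $\|\Sigma\|$ is bounded on the family. The logarithmic Sobolev inequality of Bauerschmidt and Dagallier [1] also rests on [6], and assumes in addition that the interaction matrix has bounded norm.
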